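\documentclass[reqno]{amsart}
\usepackage{amssymb}
\title[Formation of the Stokes corner]{Formation of the Stokes corner and non-uniqueness for gravity water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\numberwithin{equation}{section}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\eps{\varepsilon}
\def\M{\mathcal M}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\begin{abstract}
We show that the $120^\circ$ corner flow of Stokes does not determine its own future. The two-dimensional irrotational water-wave equations, with gravity as the only force, have infinitely many self-similar solutions which start from this flow and whose free surface is of class $C^{2,1/2}$ at all positive times. Reversing time, we obtain classical solutions which form the Stokes corner in finite time. The crests of these solutions are close to the almost-highest wave of Longuet-Higgins and Fox, and their sizes form an asymptotically geometric sequence.
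\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let an ideal fluid occupy the planar region $D(t)=\{y<\eta(t,x)\}$ and move irrotationally under gravity, without surface tension. When the gravity constant is $1$, the velocity potential $\phi$ satisfies
\begin{equation}\label{ww}
\begin{aligned}
\Delta\phi&=0&&\text{in }D(t),\\
\eta_t+\phi_x\eta_x&=\phi_y&&\text{on }\partial D(t),\\
P:=-\phi_t-\tfrac12|\nabla\phi|^2-y&=0&&\text{on }\partial D(t).
\end{aligned}
\end{equation}
Here $P$ is the pressure. In 1880 Stokes \cite{St} found the steady solution
\[
\eta_0(x)=-|x|/\sqrt3,\qquad \phi_0=\tfrac23R^{3/2}\sin(3\vartheta/2),\qquad (x,y)=(R\sin\vartheta,-R\cos\vartheta),
\]
and proposed it as the local form of the highest wave. His conjecture was proved by Amick, Fraenkel and Toland \cite{AFT} and by Plotnikov \cite{Pl}. Varvaruca and Weiss \cite{VW} removed the hypotheses of symmetry, monotonicity and isolatedness: if the air has locally finitely many components, the Stokes corner flow is the blow-up limit at every stagnation point of a steady free surface.

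These theorems identify the singularity of steady waves. They leave open the role of the corner in the evolution \eqref{ww}, and in particular the following questions:
\begin{itemize}
\item[(i)] Can a surface of bounded curvature develop the Stokes corner in finite time?
\item[(ii)] Must a fluid which starts as the Stokes corner flow remain in that state?
\end{itemize}
For regular data, \eqref{ww} is locally well-posed \cite{Wu97}, and a surface in $H^s$ with $s>2$ is regular enough \cite{ABZ}. Regular surfaces can touch themselves in finite time \cite{CCFGG,CS}, but in these splash singularities the curvature stays bounded. There is also an existence theory for surfaces which have an acute crest from the outset \cite{KW,Wu19,Ag,CEG}. In the class of \cite{KW,Wu19} the crest falls freely, and an angle of $120^\circ$ is excluded. The formation of corners was discussed on a formal level by Longuet-Higgins \cite{LH}, and self-similar waves without gravity were studied by Wu \cite{Wu12}. To our knowledge both questions have been open.

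We answer the second question in the negative. Let $\mu=0.714\ldots$ be the positive root of
\begin{equation}\label{mu}
\sqrt3\,\mu\tanh(\pi\mu/2)=1 .
\end{equation}

\begin{theorema}
There is a sequence of distinct self-similar solutions
\[
\eta(t,x)=t^2\eta_k(x/t^2),\qquad \phi(t,x,y)=t^3\phi_k(x/t^2,y/t^2),\qquad k\ge1,
\]
of \eqref{ww} for $t>0$, with the following properties.

(i) The function $\eta_k$ belongs to $H^3_{\rm loc}(\R)\subset C^{2,1/2}_{\rm loc}(\R)$, and is smooth except possibly at one point. The velocity $\nabla\phi_k$ is locally $C^{1,1/2}$ up to the surface. The pressure is positive in the fluid, and its outer normal derivative is negative on the surface.

(ii) The initial state is the Stokes corner flow: with $D_0=\{y<\eta_0(x)\}$,
\begin{gather*}
\sup_{\R}|\eta(t,\cdot)-\eta_0|\le C_kt^2,\qquad
\sup_{D(t)\cap D_0}|\nabla\phi-\nabla\phi_0|\le C_kt,\\
\int_{D(t)\cap D_0}|\nabla\phi-\nabla\phi_0|^2\le C_kt^6 .
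\end{gather*}

(iii) There are lengths $l_k\to0$ with $l_{k+1}/l_k\to e^{-2\pi/(3\mu)}=0.053\ldots$ such that $l_k^{-1}\eta_k(l_kx)$ converges locally uniformly to the profile of the almost-highest wave of Proposition \ref{inner}.
\end{theorema}

Thus the corner can round itself off spontaneously. It can also wait for an arbitrary time before doing so. The reflection $(t,x,\phi)\mapsto(-t,-x,-\phi)$ preserves both \eqref{ww} and the corner flow, so the first question has a positive answer:

\begin{theoremb}
There are infinitely many classical solutions of \eqref{ww} for $t<0$, with the regularity stated in Theorem A (i), which converge to the Stokes corner flow as $t\nearrow0$ in the sense of Theorem A (ii). The surface remains a graph of bounded slope, and its curvature near the crest blows up like $t^{-2}$.
\end{theoremb}

Two limitations should be stated. Like the corner flow itself, our solutions fill an asymptotically wedge-shaped region, and we do not transplant them to periodic waves. Also, we do not obtain $C^\infty$ surfaces. The exceptional point is the position of the particle which is at the corner at time $0$. Ripples accumulate at this particle, and the linearized equations suggest that their height at distance $s$ behaves like $s^6\cos(\mathrm{const}/s)$.

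The proof replaces the corner by a small copy of the steady almost-highest wave of Longuet-Higgins and Fox \cite{LF1}. The tail of that wave oscillates about the corner in the logarithm of the distance. It can be matched to a self-similar outer flow only for particular phases, and this selects the lengths $l_k$. For steady waves such a matching was carried out formally in \cite{LF2}. The principle that an unstable cone may have many self-similar resolutions is familiar from mean curvature flow \cite{ACI} and harmonic map flow \cite{GR}; compare also \cite{JS}.

There are two main difficulties. The self-similar equation has an irregular singular point at the exceptional particle, which we treat in Section \ref{secindex}. Moreover, the linearization at the corner flow is not self-adjoint and its energy is indefinite. We determine its kernel by a Reflection Formula (Theorem \ref{kernel}), which pairs the Mellin transform of a solution at $\zeta$ with that at $-\bar\zeta$. The non-degeneracy of the almost-highest wave is proved in Section \ref{secinner}. It rests on a Rellich-type identity and on Lewy's continuation across the free surface \cite{Le}, a tool which Plotnikov \cite{Pl} brought to bear on extreme waves.

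\section{Notation}\label{notation}

The variable $w$ ranges over the upper half-plane or over its boundary $\R$, and a prime denotes $d/dw$. We write $H$ for the Hilbert transform, $\Lambda=H\partial_w$ and $P_\pm=(1\pm iH)/2$. A decaying function $h$ on $\R$ is called holomorphic if $P_-h=0$, that is, if $\Im h=H\Re h$.

For $\eps\in[0,1]$ let $r=\eps+|w|$. The space $H^k_{\alpha,\alpha'}$ has the squared norm
\[
\sum_{j\le k}\int_\R|r^jh^{(j)}|^2\,r^{-2\alpha-1}(1+r)^{2\alpha-2\alpha'}\,dw ,
\]
and $H^k_\alpha=H^k_{\alpha,\alpha}$. For $k\ge1$ its elements are $O(r^\alpha)$ where $r\le1$ and $O(r^{\alpha'})$ where $r\ge1$. We call $\alpha$ and $\alpha'$ the exponents at $0$ and at $\infty$. If $\alpha,\alpha'\in(-1,0)$, then $H$ is bounded on $H^k_{\alpha,\alpha'}$ uniformly in $\eps$, because the weight is of class $A_2$ and $H$ commutes with $\partial_w$ and $w\partial_w$.

Put
\[
w_*=1/12,\qquad s=w-w_*,\qquad \lambda=\sqrt3/4,\qquad I=(1/24,1/8).
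\]
We fix smooth cut-off functions $\chi,\chi_1,\chi_0$, supported in $I$, $(1/30,1)$ and $(-1/40,1/40)$, and equal to $1$ near $w_*$, $\bar I$ and $0$ respectively.

For $j\geq1$ let $E_j$ be the Hilbert space of sums of a polynomial of degree less than $j$ and an element of $s^jL^2(I)$. For $h\in E_j$ we denote by $h(w_*)$ the value of the polynomial at $w_*$. Integration and multiplication by $s$ map $E_j$ to $E_{j+1}$, and $E_{j+1}\cap H^1(I)$ is compactly embedded in $E_j$. The Hilbert transform preserves $E_j$, since $H(s^jh)-s^jHh$ is a polynomial when $h$ has compact support. If $h,k\in E_j$ and $|h-h(w_*)|\le C|s|$, then
\begin{equation}\label{product}
hk-h(w_*)k-k(w_*)h\in E_{j+1}.
\end{equation}

For $\alpha\in(-1/3,0)$ we define, with their natural norms $\|\cdot\|_\alpha$,
\begin{align*}
X^\alpha_\eps&=\{u\in H^2_{\alpha,-1/6}\text{ holomorphic}:\ u'\in E_4,\ s^2u''-i\lambda u'\in E_5\},\\
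Y^\alpha_\eps&=\{g\in H^1_{\alpha,1/2}\text{ real}:\ g'\in E_5\}.
\end{align*}
We omit $\alpha$ when it equals $-1/6$. Every $u\in X_\eps^\alpha$ satisfies $u''\in E_2$, and $u\in E_6$ by an integration by parts. Constants implied by $\lesssim$ do not depend on $\eps$.

\section{Notion of solution and linearization}

We use the coordinate $z=x-iy$, so that $\Im z$ is the depth. Let $D$ and $\phi$ be the domain and the potential of a self-similar solution at $t=1$, and put $\Phi=\phi-|z|^2$. The boundary conditions in \eqref{ww} become
\begin{equation}\label{ss}
\partial_\nu\Phi=0,\qquad \tfrac12|\nabla\Phi|^2+3\Phi+|z|^2-\Im z=0\qquad\text{on }\partial D .
\end{equation}
Let $z(w)$ map the upper half-plane conformally onto $D$, and write $\phi=\Re f(w)$ and $J=|z'|^2$. The first condition says that $m=f'-2\bar zz'$ is real on $\R$, and then $m=\Phi'$ there. Given $z$ and a number $\rho>0$, we enforce this by setting
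\begin{equation}\label{m}
f'=\rho+2(i-H)\Im(\bar zz'),\qquad m=\rho-2\Re(\bar zz')-2H\Im(\bar zz').
\end{equation}
The additive constant in $f$ is free. Hence the second condition in \eqref{ss} says that
\begin{equation}\label{B}
B(z):=\frac{m^2}{2J}+3\int_0^wm+|z|^2-\Im z\quad\text{is constant on }\R .
\end{equation}
We put $b=m/J$.

The corner flow corresponds to $z_0=i(-3iw/2)^{2/3}$, $f=w$ and $\rho=1$. With the real variable $\xi=(12w)^{1/3}$, it has
\begin{equation}\label{stokes}
|z_0|=\frac{\xi^2}4,\quad J=\frac4{\xi^2},\quad \partial_w=J\partial_\xi,\quad m=1-\xi,\quad a:=\Re z_0'=\frac{\sqrt3}{|\xi|}.
\end{equation}
So $m$ vanishes only at $w_*$, where $m'=-4$. Let $L$ be the linearization of $B$ at $z_0$, and let $\mathcal D=3+b\partial_w=3+(1-\xi)\partial_\xi$.

\begin{lemma}\label{lin}
For a variation $u$ of $z_0$, write $n=u/z_0'=T+iN$ and $\delta f-n=\phi_1+i\psi_1$. Then
\begin{equation}\label{lineq}
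\psi_1'=-(mN)'-4JN=-J\mathcal DN,\qquad Lu=\mathcal D\phi_1-aN+\mathrm{const}.
\end{equation}
\end{lemma}

\begin{proof}
Since $1=m+2\bar z_0z_0'$, we have $n'=(mn)'+2Jn+2\bar z_0u'$. Therefore
\[
\delta m=\delta f'-2J\bar n-2\bar z_0u'=(\phi_1+i\psi_1)'+(mn)'+4iJN .
\]
The imaginary part is the first identity, and the real part is $\delta m=(\phi_1+mT)'$. Insert this into
\[
Lu=b\,\delta m-\frac{m^2}J\Re\frac{u'}{z_0'}+3\int_0^w\delta m+\Re\big((2\bar z_0+i)u\big).
\]
The terms containing $T$ add up to $T\,B(z_0)'=0$. The others give the second identity, because $z_0''/z_0'$ and $\bar z_0z_0'$ are real.
\end{proof}

Near $0$, the operator $JL$ is modeled on the case $t=1$ of
\[
\Lambda_t=\Lambda-\frac{t}{\sqrt3|w|},\qquad 0\le t\le1,
\]
acting on $N$. On even and odd functions homogeneous of degree $\nu$, the operator $|w|\Lambda_t$ multiplies by
\begin{equation}\label{symbol}
-\nu\tan\frac{\pi\nu}2-\frac t{\sqrt3}\qquad\text{and}\qquad \nu\cot\frac{\pi\nu}2-\frac t{\sqrt3}
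\end{equation}
respectively. At a zero, $\nu^2$ is an eigenvalue of a Robin problem on the half-circle, so all zeros are real or purely imaginary. It follows that there is no zero with $0<\Re\nu<1/3$. By the Mellin transform, for $\eps=0$,
\begin{equation}\label{cone}
\Lambda_t:H^{k+1}_\nu\to H^k_{\nu-1}\text{ is an isomorphism if }0<\nu<1/3 .
\end{equation}
For $t=1$, the only zeros of the even symbol in $|\Re\nu|\le3/2$ are the simple zeros $\pm i\mu$. They give the two-dimensional real space
\[
\M=\big\{e_A=iz_0'\big(A(-iw)^{i\mu}+\bar A(-iw)^{-i\mu}\big):A\in\C\big\}.
\]
By \eqref{mu}, each $e_A$ solves the linearization at $z_0$ of the steady equation $1/(2J)=\Im z$. Hence $Le_A$ is bounded near $0$ and is $O(|w|^{1/3})$ at infinity, and $Le_A\in Y^\alpha_0$.

\section{The almost-highest wave}\label{secinner}

In this section $\eps=1$. The following solution was computed in \cite{LF1}, and was studied rigorously as a limit of periodic waves by McLeod \cite{McL}.

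\begin{proposition}\label{inner}
There is a function $z_*$, holomorphic near the closed upper half-plane, with $z_*(-\bar w)=-\overline{z_*(w)}$ and $z_*'=e^{-\tau+i\theta}$, such that:

(i) $e^{2\tau}=2\Im z_*$ on $\R$, $\tau(0)=0$, and $0<\theta\le\pi/5$ where $\Re w>0$ and $\Im w\geq0$.

(ii) $z_*=z_0+e_A+O(|w|^{-5/6})$ at infinity, for some $A\in\C$. If $A=0$, then $\log(z_*'/z_0')=O(|w|^{-5/2})$. These expansions may be differentiated.
\end{proposition}

\begin{proof}
For a steady wave parametrized by its complex potential, Bernoulli's law gives
\begin{equation}\label{G}
G:=e^{3\tau}=G(0)+3\int_0^w\sin\theta\qquad\text{on }\R,
\end{equation}
and the outer normal derivative of $\theta$ is $\tau'=\sin\theta/G$. By \cite{KN,To} there are symmetric periodic waves on deep water, monotone between crest and trough, whose periods in $w$ tend to infinity when they are scaled so that $G(0)=1$. By \cite{Am} their inclination is less than $\pi/5$.

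The positive harmonic function $\theta$ on a half-period has normal derivative at least $\theta/(2G)$. Hence $\int_\R v^2/(2G)\le\iint|\nabla v|^2$ for test functions $v$ vanishing on the lateral sides. A bump function of width $w/2$ gives $G(w)\gtrsim w$. Since the Neumann data are bounded, a subsequence converges locally in $C^1$ to a solution on the half-plane, and $G\simeq1+|w|$. So $\theta\not\equiv0$, and $\theta>0$ for $\Re w>0$ by Hopf's lemma. Analyticity across $\R$ is Lewy's theorem \cite{Le}. Part (ii) is proved in the Appendix.
\end{proof}

\begin{lemma}\label{pick}
For $w>0$ we have $-1<w\,(\log(G\cos\theta))'<3$.
\end{lemma}

\begin{proof}
On $\R$, the function $Q=2\Im z_*=e^{2\tau}$ satisfies $iQ'=z_*'-1/(z_*'Q)$. We continue $Q$ holomorphically into the first quadrant by solving this equation upwards along vertical lines. Write $Q=|Q|e^{i\gamma}$, and use a dot for the vertical derivative. Then
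\begin{align*}
|Q|\dot\gamma&=e^{-\tau}\sin(\theta-\gamma)+e^\tau|Q|^{-1}\sin(\theta+2\gamma),\\
(\Im Q^2)\dot{}&=2|Q|e^{-\tau}\sin(\theta+\gamma)+2e^\tau\sin\theta .
\end{align*}
The first right-hand side is positive at $\gamma=0$ and negative at $\gamma=\pi/2$. So $\gamma$ stays in $(0,\pi/2)$, $\Im Q^2$ increases, and the continuation exists in the whole quadrant.

Thus $\Im Q$ and $\Im Q^2$ are positive harmonic functions there which vanish on the positive real axis. By Poisson's formula in the variable $w^2$, both $Q'$ and $(Q^2)'$ have the form
\[
w\Big(c+\int_{[0,\infty)}\frac{d\sigma(y)}{(w^2+y)^2}\Big),\qquad c\ge0,\quad\sigma\ge0,
\]
for $w>0$. It follows that $Q^2\ge w(Q^2)'/2$, so that $d:=w\tau'\in(0,1/2]$. As $Q'=2e^{-\tau}\sin\theta$, it also follows that $d-3\le w\theta'\cot\theta\le d+1$. The quantity in the lemma equals $3d-\tan^2\theta\,(w\theta'\cot\theta)$, and $\tan^2\theta<3/5$. This gives both bounds.
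\end{proof}

Let $L_*$ be the linearization of $1/(2J)-\Im z$ at $z_*$. The computation of Lemma \ref{lin} gives
\[
L_*u=e^{2\tau}(\Lambda-\kappa)\Im(u/z_*'),\qquad \kappa=\frac{\cos\theta}G-\theta'=\frac1{\sqrt3|w|}+O(w^{-2}).
\]

\begin{proposition}[Non-degeneracy]\label{nondeg}
In Proposition \ref{inner} we have $A\ne0$. For each $\alpha\in(-1/3,0)$, the operator $L_*$ is an isomorphism from $\{u\in H^2_\alpha\text{ holomorphic}:u'(0)=0\}$ onto the real functions in $H^1_\alpha$.
\end{proposition}

\begin{proof}
Suppose that $L_*u=0$, and write $h=-u'/z_*'=h_1-ih_2$. Linearizing \eqref{G} gives $(Gh_1)'=h_2\cos\theta$. Hence, provided that the boundary terms vanish,
\begin{equation}\label{rellich}
\Im\int_\R w^jh^2\,dw=\int_\R\Big(\frac{w^j}{G\cos\theta}\Big)'(Gh_1)^2\,dw .
\end{equation}
By Lemma \ref{pick}, the weight on the right is negative for $j=-1$ and positive for $j=3$. The left side vanishes by Cauchy's theorem in two cases: when $j=-1$, $h(0)=0$ and $h$ decays like a power, and when $j=3$ and $h=O(|w|^{-5/2})$. In either case $h=0$.

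Translation and scaling give the solutions $u=z_*'$ and $u=wz_*'-\frac23z_*$, for which $h(0)=-i\theta'(0)\neq0$ and $h(0)=-1/3$. If $A$ were zero, the second would have $h=O(|w|^{-5/2})$, which is impossible. By the case $j=-1$, these two solutions span the kernel of $L_*$ in $H^2_\alpha$.

It remains to show that $\Lambda-\kappa:H^1_\nu\to H^0_{\nu-1}$ is onto for $\nu=\alpha+1/3$; the second derivative is then controlled by the equation. The range is closed, by \eqref{cone} near infinity and ellipticity on bounded sets. An element $N\in H^0_{-\nu}$ of its annihilator solves $\Lambda N=\kappa N$, and hence lies in $H^k_{-\nu}$ for all $k$. It gives a solution of $L_*u=0$ with $h=O(|w|^{-1-\nu})$. For the two solutions above, the leading terms of $h$ are $1/(3w)$ and a non-zero combination of $w^{-1\pm i\mu}$. These are independent, so $N=0$.
\end{proof}

\section{The index of the linearized operator}\label{secindex}

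In this section and the next, $\eps=0$ and the coefficients are those of \eqref{stokes}.

\begin{proposition}\label{index}
For $\alpha\in(-1/3,0)$, the map $(u,C)\mapsto Lu+C$ from $X_0^\alpha\times\R$ to $Y_0^\alpha$ is Fredholm of index $-1$.
\end{proposition}

\begin{proof}
Let $\nu=\alpha+1/3$. We identify $u$ with $n=u/z_0'$ and with $N=\Im n\in H^2_{\nu,1/6}$. Then $n'=(i-H)N'$, and the conditions at $w_*$ have the same form for $n$ as for $u$. By Lemma \ref{lin}, after rescaling $C$, the map is
\[
\mathcal L(N,C)=\mathcal D\Big(C+\int_0^wH\big((mN)'+4JN\big)\Big)-aN .
\]
We write $\equiv$ for equality up to compact operators. A term is compact if it is of lower order on compact subsets of $\R\setminus\{0\}$, gains a power of $|w|$ at $0$ and at $\infty$, and has its derivative in $E_6$. We also use that $H$ commutes with smooth functions up to smoothing operators.

\emph{Step 1: the operator near $w_*$.} On the support of $\chi_1$ we have $\phi_1'=-mT'-3JT$ up to a smoothing term, since $m'=-J$. Hence $\phi_1=-mT-4\int JT$ in the same sense. As $T\in E_6$,
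\[
\chi_1\mathcal L\equiv-\chi_1\Re\Big(\frac{m^2}Jn'+\chi(6m-ia)n\Big)
=-\chi_1\frac{m^2}{Js^2}\Re(s^2n'+\chi\tilde qn).
\]
Here $\tilde q$ is smooth, $\tilde q(w_*)=-i\lambda$ and $\Re\tilde q'(w_*)=-6$. Choose a bounded rational function $q$, with poles in the lower half-plane, such that $q-\tilde q=O(s^2)$.

\emph{Step 2: a model equation.} Let $Z=\{h\in H^1_{\nu-1,-5/6}:h'\in E_5\}$. We claim that $n\mapsto(s^2n'+qn)/(s+i)^2$ is an isomorphism from $X_0^\alpha$ onto the holomorphic functions in $Z$.

The homogeneous solution $E=\exp(-\int q/s^2)$ has non-zero limits at $0$ and at $\infty$. Near $w_*$ it equals $s^{-q'(w_*)}e^{-i\lambda/s}$ times a non-vanishing analytic function, so that $|E|\simeq s^6$ on $I$. Since $n(0)=0$, the only candidate for a solution of $s^2n'+qn=k$ is
\[
n=E\int_0^w\frac{k}{s^2E},
\]
the path lying in the upper half-plane. Hardy's inequality gives the required bounds at $0$ and at $\infty$.

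Because $q(w_*)\ne0$, we may subtract a polynomial from $n$ near $w_*$ so that $k\in s^6L^2$ and $k'\in s^5L^2$. Then $(n/E)'\in s^{-2}L^2$, and Hardy's inequality on each side of $w_*$ gives $n\in s^5L^2$. Next $(s^2n'/E)'=(k'-q'n)/E\in s^{-1}L^2$, so $n'\in s^4L^2$. The differentiated equation now gives $s^2n''-i\lambda n'\in E_5$. Finally, $|e^{-i\lambda/s}|$ decreases along rays approaching $w_*$. So $n$ has at most polynomial growth there and belongs locally to the Hardy space. This proves the claim.

The map $h\mapsto\Re\big(\frac{s+i}{s-i}h\big)$ sends the holomorphic functions in $Z$ onto the real ones. Its kernel consists of the functions $i(c_0+c_1s)/(s+i)^2$ with $c_0,c_1\in\R$. Therefore
\begin{equation}\label{two}
n\mapsto\frac{\Re(s^2n'+\chi\tilde qn)}{1+s^2}\equiv\frac{\Re(s^2n'+qn)}{1+s^2}\quad\text{has index }2 .
\end{equation}

\emph{Step 3: an elliptic comparison operator.} Let $m_1$ be a complex-valued function without zeros such that $m_1-m\in C_0^\infty(I)$. On pairs $(N,C)$ with complex values, where $N\in H^2_{\nu,1/6}$ and $N''\in E_5$, consider
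\[
\mathcal T(N,C)=\Big(3+\frac{\bar m_1}J\partial_w\Big)\Big(C+\int_0^wH\big((m_1N)'+4JN\big)\Big).
\]
For each of the two first-order operators in this formula, the homogeneous solutions grow like $|w|$ and are not admissible at infinity. The operator $N\mapsto(m_1N)'+4JN$ is solved from $N(0)=0$, with one condition at each of $\pm\infty$. So it has index $-2$ as a map into $\{h\in H^1_{\nu-1,-1/2}:h'\in E_5\}$. On that space $H$ is invertible. The remaining factor is solved from $\pm\infty$, with the one condition that the limits at $0$ agree. So it has index $-1$, and $\mathcal T$ has index $-3$.

Define $\mathcal S(N,C)=(\tilde N,C)$ by
\[
\Lambda\tilde N=-\frac{m^2}{|m_1|^2s^2}\Re(s^2n'+\chi\tilde qn).
\]
By \eqref{two}, the complexification of $\mathcal S$ has index $2$ as a map into the domain of $\mathcal T$. The principal part of $\mathcal T$ is $|m_1|^2J^{-1}\Lambda$, so Step 1 gives $\chi_1\mathcal T\mathcal S\equiv\chi_1\mathcal L$. Since $\Lambda(\tilde N-N)$ is supported in $I$, we also have $(1-\chi_1)\mathcal T\mathcal S\equiv(1-\chi_1)(\mathcal L+a)$. Multiplication by $a$ is compact away from $0$ and $w_*$. Hence $\mathcal L_0:=\mathcal L+\chi_0a\equiv\mathcal T\mathcal S$ has index $-1$.

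\emph{Step 4: the corner.} Let $\mathcal L_t=\mathcal L_0-t\chi_0a$ for $0\le t\le1$. By \eqref{stokes}, $\chi_0Jm^{-2}\mathcal L_t(N,C)\equiv\Lambda_t(\chi_0N)$. So \eqref{cone} bounds $\chi_0N$ by $\mathcal L_t(N,C)$ and compact terms. Together with the Fredholm estimate for $\mathcal L_0$, this shows that every $\mathcal L_t$ is semi-Fredholm. The index does not depend on $t$.
\end{proof}

\section{The Reflection Formula}

\begin{theorem}\label{kernel}
The solutions $(u,C,e)\in X_0\times\R\times\M$ of $L(u+e)+C=0$ form a space of dimension at most one. If $e=0$, then $u=0$ and $C=0$.
\end{theorem}

\begin{proof}
Apply Lemma \ref{lin} to $u+e$. With a suitable constant in $\phi_1$,
\begin{equation}\label{sys}
\mathcal D\phi_1=\sqrt3N/|\xi|,\qquad \mathcal DN=-\partial_\xi\psi_1 .
\end{equation}
At infinity, $N$ and $\phi_1$ have exponents $1/6$ and $1/2$. The solution $(1-\xi)^3$ of $\mathcal Dh=0$ has exponent $1$. So the first equation and Hardy's inequality improve the exponent of $\phi_1$ to $-1/6$, and then $\psi_1=H\phi_1+\mathrm{const}$. The second equation improves the exponent of $N$ to $-1/2$, and the first improves that of $\phi_1$ to $-5/6$.

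We now allow complex linear combinations of solutions of \eqref{sys}. Let $j\in\{\mathrm e,\mathrm o\}$ indicate the even or odd part, let $j^*$ be the other index, and put
\[
c_j(\zeta)=\Gamma(4-\zeta)\int_0^\infty(\phi_1)_j\,\xi^{-\zeta-1}d\xi,\qquad
d_j(\zeta)=\Gamma(4-\zeta)\int_0^\infty N_j\,\xi^{-\zeta-1}d\xi .
\]
These are holomorphic for $-5/2<\Re\zeta<0$ and $-3/2<\Re\zeta<0$ respectively. The Mellin symbols of $H$ are $h_{\mathrm e}=-\tan(\pi\zeta/6)$ and $h_{\mathrm o}=\cot(\pi\zeta/6)$. Thus \eqref{sys} becomes
\[
c_j(\zeta-1)+\zeta c_{j^*}(\zeta)=\sqrt3\,d_j(\zeta),\qquad
d_j(\zeta-1)+\zeta d_{j^*}(\zeta)=-\zeta h_j(\zeta)c_j(\zeta).
\]
With the even functions $A_j=\zeta^2+\sqrt3\,\zeta h_j$, we obtain for $-1/2<\Re\zeta<0$
\begin{equation}\label{rec}
A_j(\zeta)c_j(\zeta)+(2\zeta-1)c_{j^*}(\zeta-1)+c_j(\zeta-2)=0 .
\end{equation}

Near $0$, the function $\phi_1$ is the sum of a constant, an odd combination of $|\xi|^{\pm3i\mu}$, and a term of exponent $1/6$. The odd combination vanishes only if $e=0$. By \eqref{symbol}, $A_j$ has no zero with $0<\Re\zeta<1$. Hence $c_j$ extends meromorphically to $-5/2<\Re\zeta<1$. The only possible poles are a simple pole of $c_{\mathrm e}$ at $0$ and simple poles of $c_{\mathrm o}$ at $\pm3i\mu$, whose residues we call $R_\pm$. Owing to the Gamma factor, $c_j$ decays exponentially as $|\Im\zeta|\to\infty$.

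The functions $\tilde c_j(\zeta)=\overline{c_j(\bar\zeta)}$ also satisfy \eqref{rec}. For $|\Re\zeta|<1$ define
\[
W_j(\zeta)=A_j(\zeta)c_j(\zeta)\tilde c_j(-\zeta)+c_{j^*}(\zeta-1)\tilde c_{j^*}(-\zeta-1).
\]
Let $0<\Re\zeta<1$. Using \eqref{rec} for $\tilde c_{j^*}$ at $1-\zeta$, and then for $c_j$ at $\zeta$, we find the Reflection Formula
\begin{equation}\label{refl}
\begin{aligned}
W_{j^*}(\zeta-1)&=c_{j^*}(\zeta-1)\big[(2\zeta-1)\tilde c_j(-\zeta)-\tilde c_{j^*}(-\zeta-1)\big]+c_j(\zeta-2)\tilde c_j(-\zeta)\\
&=-W_j(\zeta).
\end{aligned}
\end{equation}
The function $W_{\mathrm e}$ has no pole in $|\Re\zeta|<1$, because $A_{\mathrm e}$ has a double zero at $0$. By \eqref{refl}, $W_{\mathrm o}$ therefore extends to a meromorphic function of period $2$. It tends to zero as $|\Im\zeta|\to\infty$, and its only poles in a period are $\pm3i\mu$. The residues $\mp A_{\mathrm o}'(3i\mu)|R_\pm|^2$ must add up to zero. So
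\begin{equation}\label{equal}
|R_+|=|R_-| .
\end{equation}
If both residues vanish, then $W_{\mathrm o}=0$ by Liouville's theorem. For real $y$,
\[
W_{\mathrm o}(iy)=A_{\mathrm o}(iy)|c_{\mathrm o}(iy)|^2+|c_{\mathrm e}(iy-1)|^2 ,
\]
and $A_{\mathrm o}(0)=6\sqrt3/\pi>0$. So $c_{\mathrm o}$ and $c_{\mathrm e}$ vanish on segments, and $\phi_1=N=0$. Thus $(R_+,R_-)$ embeds the complexified space of solutions in $\C^2$. By \eqref{equal} the image is not all of $\C^2$.
\end{proof}

\begin{corollary}\label{outer}
There is $g_*\in C_0^\infty(\R\setminus\{0\})$ such that $(u,C,\beta)\mapsto Lu+C+\beta g_*$ is an isomorphism from $X_0^\alpha\times\R^2$ onto $Y_0^\alpha$ for $-1/6\le\alpha<0$. Let $\ell(g)$ be the value of $\beta$ which corresponds to $g$. Then $e\mapsto\ell(Le)$ is not identically zero on $\M$.
\end{corollary}

\begin{proof}
The map of Proposition \ref{index} is injective, so its range has codimension one. By density we can choose $g_*$ outside the range for $\alpha=-1/6$, and then it is outside the smaller ranges too. If $\ell\circ L$ vanished on $\M$, the space in Theorem \ref{kernel} would have dimension two.
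\end{proof}

\section{Rounding the corner}

Fix $M$, let $\eps$ be small, and let $|p|,|\rho-1|\le M\eps$. Constants in this section may depend on $M$. Put
\[
z_\eps(w)=\eps^{2/3}z_*(w/\eps),\qquad z_a(w)=z_\eps(\rho(w-p)),\qquad e^\eps=e_{A\eps^{-i\mu}}\in\M .
\]
Then $\rho^2/(2|z_a'|^2)=\Im z_a$ on $\R$, $|z_a'|\simeq r^{-1/3}$, and $|z_a^{(j)}|\lesssim r^{2/3-j}$. We look for $z=z_a+u$ with $u\in X_\eps$.

The space $X_\eps$ prescribes the position and the frequency of the ripples. The parameters $p,\rho$ will be used to make these correct, and in the meantime we modify the equation. With $m$ as in \eqref{m}, and with $b_0$ the function $b$ of the corner flow, let
\begin{gather*}
m_*=m(w_*),\qquad c=\Big(2\bar z+i-\frac{i\lambda m'^2}{Jz'}\Big)(w_*),\\
F(u)=\frac{(m-m_*\chi)^2}{2J}+m_*\chi b_0+3\int_p^wm+|z|^2-\Im z-\chi\Re(cu).
\end{gather*}
For the corner flow, $m_*=c=0$ and the linearization of $F$ is still $L$.

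\begin{lemma}\label{nonlin}
On a ball $\|u\|\le c_0\eps^{5/6}$ of $X_\eps$, the map $u\mapsto F(u)-F(0)$ is of class $C^2$ with values in $Y_\eps$, and $\|D^2F\|\lesssim\eps^{-5/6}$. For each $\alpha\in(-1/3,0)$, the operator $L_\eps=DF(0):X_\eps^\alpha\to Y_\eps^\alpha$ is bounded uniformly in $\eps$.
\end{lemma}

\begin{proof}
Let $m_a$ be the value of $m$ for $u=0$. We have $\Im(\bar z_az_a')=O(\eps r^{-2/3})$, together with its derivatives $r^j\partial_w^j$, and $H$ preserves such bounds. So $|m_a|+r|m_a'|\lesssim(1+r)^{1/3}$. The space $H^1_{-5/6}$ is an algebra with constant $O(\eps^{-5/6})$. The functions $u'/z_a'$ and $(1+r)^{-1/3}(m-m_a)$ have norm $O(\|u\|)$ in it, and $m-m_a\in H^1_{-1/2}$. Expanding $m^2/J$ in these two functions, and using Hardy's inequality for the integral, gives the bounds in $H^1_{-1/6,1/2}$. The linear terms are estimated in the same way for other $\alpha$.

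We turn to the condition at $w_*$. On $I$ we have $m=-4\Re P_-(\chi_1\bar zz')$ up to a smooth term. Write $\chi_1\bar z=\chi_1\Pi+R$, where $\Pi$ is the Taylor polynomial of degree four. Since $z'$ is holomorphic, $P_-(\chi_1\Pi z')$ is smooth. Also $R=O(|s|^{9/2})$ and $R'\in s^4L^2$, so $(Rz')'\in s^4L^2$. Hence $m'\in E_4$ and $m\in E_5$. Now differentiate $F(u)$ in $w$ and use \eqref{product}. Modulo $E_5$, the only terms left are
\[
\Re\Big\{-\frac{m'^2}{Jz'}(w_*)\,s^2u''+(2\bar z+i)(w_*)\,u'-cu'\Big\}.
\]
They cancel modulo $E_5$, because $s^2u''-i\lambda u'\in E_5$. Every step is a bounded multilinear operation or the inversion of a function bounded away from zero. This gives the bounds for the derivatives of $F$.
\end{proof}

For $g\in Y_\eps$ write $g^{\rm in}=\chi_0(w/\sqrt\eps)\,g$ and $g^{\rm out}=g-g^{\rm in}$.

\begin{lemma}\label{error}
As $\eps\to0$, we have $F(0)^{\rm in}=o(\eps)$ in $Y_\eps$ and $F(0)^{\rm out}=\eps Le^\eps+o(\eps)$ in $Y_0$.
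\end{lemma}

\begin{proof}
Since $m_a(w_*)=O(\eps)$, we have $F(0)(w)=B(z_\eps)(\rho(w-p))+O(\eps^2)$, where the error is smooth and supported in $I$. Here $B(z_\eps)$ is formed with $\rho=1$. By Proposition \ref{inner},
\[
z_\eps-z_0=O(\eps r^{-1/3}),\qquad z_\eps-z_0-\eps e^\eps=O(\eps^{7/6}|w|^{-1/2}),
\]
together with the derivatives $(w\partial_w)^j$. By \eqref{m}, the corresponding differences for $m$ are $O(\eps r^{-2/3})$ and $O(\eps^{7/6}|w|^{-5/6})$. The steady equation gives
\[
B(z_\eps)=\frac{m^2-1}{2J}+3\int_0^wm+|z_\eps|^2 .
\]
This expression vanishes at $z_0$, and its linearization in the direction $e^\eps$ is $Le^\eps$. Hence $B(z_\eps)=O(\eps)$ for $r\le1$, and
\[
B(z_\eps)-\eps Le^\eps=O\big(\eps^{7/6}(|w|^{-1/6}+|w|^{1/6})\big)\qquad\text{for }|w|\ge\eps,
\]
again with derivatives. The lemma follows.
\end{proof}

\begin{lemma}\label{inverse}
There are uniformly bounded linear maps $g\mapsto(u,C,\beta)$ from $Y_\eps$ to $X_\eps\times\R^2$, strongly continuous in $(\eps,p,\rho)$, such that $\beta=\ell(g^{\rm out})$ and
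\[
\|L_\eps u+C+\beta g_*-g\|\lesssim\eps^{1/24}\|g\| .
\]
\end{lemma}

\begin{proof}
Let $\|g\|=1$. Then $\|g^{\rm in}\|_{-1/4}\lesssim\eps^{1/24}$ and $\|g^{\rm out}\|_{-1/12}\lesssim\eps^{-1/24}$. We construct $u=u^{\rm in}+u^{\rm out}$.

Let $L^{\rm st}$ be the linearization of $\rho^2/(2J)-\Im z$ at $z_a$. By Proposition \ref{nondeg} and scaling, there is a holomorphic $v$ with $L^{\rm st}v=g^{\rm in}$ and $v'(p)=0$. Its norm is $O(1)$ in $H^2_{-1/6}$ and $O(\eps^{1/24})$ in $H^2_{-1/4}$. Put $u^{\rm in}=P_+(\chi_0v)$. This function is smooth on $I$, and
\[
\|u^{\rm in}\|\lesssim1,\qquad \|u^{\rm in}\|_{-1/4}+\|u^{\rm in}-v\|_{H^2_{-1/6}}\lesssim\eps^{1/24}.
\]
So $L_\eps u^{\rm in}=O(\eps^{1/24})$ in the norm of $Y_\eps$ outside a fixed neighborhood of $0$. Inside that neighborhood, every term of $L_\eps-L^{\rm st}$ raises the exponent by at least $1/3$, because $m_a-\rho=O(r^{1/3})$. Therefore $\|L_\eps u^{\rm in}-g^{\rm in}\|\lesssim\eps^{1/24}$.

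Next solve $Lv+C+\beta g_*=g^{\rm out}$ by Corollary \ref{outer}, and put $u^{\rm out}=w^2(w+i\eps)^{-2}v$. The norm of $u^{\rm out}$ is $O(1)$ in $X_\eps$ and $O(\eps^{-1/24})$ in $X_\eps^{-1/12}$. Moreover
\begin{equation}\label{close}
\|u^{\rm out}-v\|_{X_0}\lesssim\eps^{1/12}\|v\|_{-1/12}\lesssim\eps^{1/24}.
\end{equation}
On $|w|\le2\eps$, the norm of $L_\eps u^{\rm out}+C$ is $O(\eps^{1/12}\eps^{-1/24})$. For $|w|\ge\eps$, the coefficients of $L_\eps$ and $L$ have relative difference $O(\eps/r+\eps)$. In the non-local terms, the region $|w|\le\eps$ again contributes $O(\eps^{1/12}\|v\|_{-1/12})$. So $(L_\eps-L)u^{\rm out}$ has norm $O(\eps^{1/24})$ on $|w|\ge\eps$. Together with \eqref{close}, this proves the estimate.

The parameters enter the construction only through dilations, translations and smooth multipliers. Hence it is strongly continuous.
\end{proof}

\begin{theorem}\label{exist}
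There is a sequence $\eps_k\to0$ with $\eps_{k+1}/\eps_k\to e^{-\pi/\mu}$ such that, for $\eps=\eps_k$, equation \eqref{B} has a solution $z=z_a+u$ with $m(w_*)=0$ and $|p|+|\rho-1|+\|u\|_{X_\eps}\lesssim\eps$.
\end{theorem}

\begin{proof}
Express $(u,C,\beta)$ in terms of $g$ by Lemma \ref{inverse}. By Lemmas \ref{nonlin} and \ref{error}, the map $g\mapsto g-F(u)-C-\beta g_*$ is a contraction of a ball of radius $O(\eps)$ in $Y_\eps$. Its Lipschitz constant is $O(\eps^{1/24}+\eps^{1/6})$. The fixed point depends continuously on $(\eps,p,\rho)$ and satisfies
\[
F(u)+C+\beta g_*=0,\qquad g=-F(0)+o(\eps).
\]
By Lemma \ref{error}, Corollary \ref{outer} and the fact that $A\ne0$,
\begin{equation}\label{beta}
\beta/\eps=-\ell(Le^\eps)+o(1)=K\cos(\mu\log\eps+\delta)+o(1)
\end{equation}
with constants $K\ne0$ and $\delta$ which do not depend on $M$, $p$ or $\rho$.

For the reparametrized corner $z_0(\rho(w-p))$ we have $m_*=4p-4(\rho-1)w_*+O(\eps^2)$. If its $m_*$ vanishes, then $\Im(cz'(w_*))=\sqrt3(\rho-\rho^2)$. So the pair $(m_*,\Im(cz'(w_*)))$ has an invertible derivative $\mathcal A$ with respect to $(p,\rho)$. For our solution, Lemma \ref{error} and \eqref{close} give
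\begin{equation}\label{gauge}
\eps^{-1}\big(m_*,\Im(cz'(w_*))\big)=\mathcal A\Big(\frac p\eps,\frac{\rho-1}\eps\Big)+\mathcal B e^\eps+o(1),
\end{equation}
where $\mathcal B:\M\to\R^2$ is a fixed linear map.

Let the first term on the right of \eqref{gauge} range over a square centered at $0$ whose half-side exceeds $\sup_\eps|\mathcal Be^\eps|$. This fixes $M$. Let $\mu\log\eps+\delta$ range over $[-(k+1)\pi,-k\pi]$. For large $k$, the Poincar\'e--Miranda theorem gives a common zero of the left sides of \eqref{beta} and \eqref{gauge}. At these zeros the cosine tends to $0$, which gives the limit of $\eps_{k+1}/\eps_k$.

At such a zero, $B(z)-\chi\Re(cu)$ is constant. Since $m_*=0$, its derivative at $w_*$ is $\Re(cz')-\Re(cu')=\Re(cz_a')$. So $\Re(cz_a')=\Im(cz')=0$ at $w_*$. As $z'/z_a'$ is close to $1$, this forces $c=0$. Thus $B(z)$ is constant.
\end{proof}

\section{Conclusion}

\begin{proof}[Proof of Theorem A]
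Take the solutions of Theorem \ref{exist}, discarding finitely many. By Sobolev's inequality and the maximum principle, in the closed half-plane
\begin{equation}\label{point}
|u|+r|u'|\lesssim\eps r^{-1/6},\qquad |f'-\rho|\lesssim\eps^{5/6}r^{-1/2}.
\end{equation}
In particular $u'/z_a'=O(\eps^{1/6})$, and so $|\arg z'|<\pi/4$. Hence $z$ maps the half-plane conformally onto the region below a Lipschitz graph $\eta_k$, and we obtain a solution of \eqref{ss}. Its regularity is proved in the Appendix.

With $l_k=\eps_k^{2/3}$, \eqref{point} gives
\[
l_k^{-1}z(p+\eps w/\rho)=z_*(w)+O(\eps^{1/6}).
\]
This proves (iii). Since $\eta_k(0)/l_k\to-1/2$, the solutions are distinct for large $k$.

From now on $k$ is fixed. At infinity $z=z_0(\rho w)+O(|w|^{-1/6})$, so $\eta_k-\eta_0$ is bounded. Let $f_0$ be the inverse function of $z_0$, so that $\Re f_0=\phi_0$. For large $|w|$ put $h=f-f_0\circ z$. Then $h'=O(|w|^{-1/2})$, and $|\nabla\phi_k-\nabla\phi_0|=|h'/z'|$ is bounded. We have $3f_0=2z\,df_0/dz$ and $|df_0/dz|^2=|z|$. Hence \eqref{ss} gives, on $\R$,
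\[
(3+b\,\partial_w)\Re h=\tfrac12|h'/z'|^2+\Im z-\tfrac12|z|=O(|w|^{-1/6}).
\]
Here $b=-3w(1+O(|w|^{-1/3}))$, so the homogeneous solutions grow like $|w|$, whereas $h=O(|w|^{1/2})$. Integrating from infinity, we find $|\Re h|+|w\Re h'|=O(|w|^{-1/6})$ on $\R$. A harmonic function of sublinear growth with such boundary values has finite Dirichlet integral near infinity. The three estimates in (ii) now follow by scaling.

Finally, the pressure is superharmonic, vanishes on the surface, and is $O(|w|^{2/3})$. It is not identically zero. By the Phragm\'en--Lindel\"of principle it is positive, and Hopf's lemma gives the sign of its normal derivative.
\end{proof}

\begin{proof}[Proof of Theorem B]
For $t<0$ take $\eta=t^2\eta_k(-x/t^2)$ and $\phi=t^3\phi_k(-x/t^2,y/t^2)$. By Theorem A (iii), $\eta_k$ is not affine near its crest. So the curvature there is a non-zero multiple of $t^{-2}$.
\end{proof}

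\section{Appendix}

\begin{proof}[Proof of Proposition \ref{inner} (ii)]
The function $\theta$ is bounded, odd and harmonic, with normal derivative $\tau'$. So for $w>0$
\[
\theta(w)=\frac1\pi\int_0^\infty\log\Big|\frac{w+y}{w-y}\Big|\,\frac{\sin\theta(y)}{G(y)}\,dy .
\]
As $G\simeq1+|w|$, it follows that $\theta$ is bounded below by a positive constant for $w\ge1$. Any limit of $\theta(R\,\cdot)$ as $R\to\infty$ solves the same equation with $G=3\int_0^w\sin\theta$. By \cite{AFT}, the constant $\pi/6$ is the only solution of that equation with $\inf\theta>0$ and $\sup\theta\le\pi/3$. Hence $\Omega=\log(z_0'/z_*')$ tends to $0$ at infinity.

Use the variable $\log(-iw)=t+i\vartheta$, where $|\vartheta|\le\pi/2$. Then $\Omega=v_1\pm iv_2$ on $\vartheta=\pm\pi/2$, and \eqref{G} reads
\[
\partial_tv_1=\tfrac13\big(2e^{-3v_1}\sin(\pi/6+v_2)-1\big)=-v_1+v_2/\sqrt3+O(|\Omega|^2).
\]
Let $\Theta(t)$ be a cut-off function, equal to $0$ for $t\le t_0$ and to $1$ for $t\ge t_0+1$. Put $\hat v_j(\zeta)=\int e^{-\zeta t}\Theta v_j\,dt$. The Cauchy--Riemann equations and the boundary condition give
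\[
\hat v_2\cos\frac{\pi\zeta}2-\hat v_1\sin\frac{\pi\zeta}2=g(\zeta),\qquad (1+\zeta)\hat v_1-\frac{\hat v_2}{\sqrt3}=\hat k(\zeta).
\]
Here $k=\Theta\,O(|\Omega|^2)+\Theta'v_1$. The function $g$ comes from $\Theta'\Omega$, is entire, and is $O(e^{\pi|\Im\zeta|/2}|\zeta|^{-2})$ in vertical strips. With $\Delta=(1+\zeta)\cos(\pi\zeta/2)-\sin(\pi\zeta/2)/\sqrt3$, we obtain
\[
\hat v_1=\frac{\hat k\cos(\pi\zeta/2)+g/\sqrt3}{\Delta},\qquad \hat v_2=\frac{\hat k\sin(\pi\zeta/2)+(1+\zeta)g}{\Delta}.
\]
By \eqref{symbol} with $\nu=1+\zeta$, the only zeros of $\Delta$ in $-5/2\le\Re\zeta\le1/2$ are the simple zeros $-1\pm i\mu$.

The multipliers of $\hat k$ are $O(1/|\zeta|)$. So on the boundary $\Theta\Omega=\mathcal K*(\Theta\,O(|\Omega|^2))+O(e^{-t})$, where $e^{\gamma t}\mathcal K\in L^1$ for $0\le\gamma<1$. Take the supremum norm with weight $(e^{-9t/10}+\delta)^{-1}$. For large $t_0$ the quadratic term is absorbed, uniformly in $\delta>0$. Thus $\Omega=O(e^{-9t/10})$ and $k=O(e^{-9t/5})$.

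Moving the line of inversion to $\Re\zeta=-3/2$ shows that $\Omega$ is a combination of $(-iw)^{-1\pm i\mu}$, up to $O(|w|^{-3/2})$. If that combination vanishes, then $k=O(e^{-3t})$, and we may move the line to $\Re\zeta=-5/2$. The Phragm\'en--Lindel\"of principle extends these bounds to the strip, and Schauder estimates extend them to the derivatives. Integrating $z_*'=z_0'e^{-\Omega}$ gives the expansion of $z_*$ up to a constant. The constant is imaginary by symmetry, and it vanishes by Bernoulli's law.
\end{proof}

\begin{proof}[Proof of the regularity in Theorem A (i)]
If $h$ is holomorphic, then the Fourier transform shows that
\begin{equation}\label{comm}
\|P_-(Rh)\|_{H^j}\lesssim\|R\|_{H^j}\|h\|_{H^1}.
\end{equation}
Hence $m$ is locally as regular as $z$. By \eqref{point} and Lemma \ref{nonlin}, the only zero of $m$ is the simple zero $w_*$. Suppose that $z\in H^j$ near another point. Then \eqref{B} gives $\log J\in H^j$, so $\log z'\in H^j$ and $z\in H^{j+1}$. Thus $z$ is smooth away from $w_*$.

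Near $w_*$, the remainder $R$ in the proof of Lemma \ref{nonlin} satisfies $R/s\in H^2$. By \eqref{comm}, $m''\in E_1$. Differentiating \eqref{B} gives
\[
\frac{m^2}J\Re\frac{z''}{z'}=U:=\frac{mm'}J+3m+\Re\big((2\bar z+i)z'\big).
\]
The left side shows that $U\in s^2L^2$, and the right side shows that $U'\in E_2$. By Hardy's inequality, $U/s^2\in H^1$. So $\Re(z''/z')\in H^1$, and $z\in H^3$ near $w_*$.

The velocity on the surface is $2z+bz'$, which belongs to $H^2_{\rm loc}$. Its harmonic extension is therefore locally $C^{1,1/2}$ up to the boundary.
\end{proof}

\end{document}
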